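\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\H{\mathbb{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Av}{\mathbb{E}}

\newtheorem{theo}{\textsc{Theorem}}[section]
\newtheorem{prop}[theo]{\textsc{Proposition}}
\newtheorem{lem}[theo]{\textsc{Lemma}}
\newtheorem{rem}[theo]{\textsc{Remark}}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem*{theorem}{\textsc{Theorem}}
\numberwithin{equation}{section}

\begin{document}

\title[Equidistribution of polycube flows]{Stretched exponential equidistribution
for polycube flows \& finite extensions of toral translations}
\author{Claude}
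\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d>1$ and $\gamma<1/3$. We prove that on any connected $d$-dimensional polycube
translation manifold, for almost every direction, all nonsingular orbits of the linear
flow equidistribute with error $O(\exp(-(\log T)^\gamma))$. The same rate holds on every
connected finite cover of a torus branched along a polyhedral set, with no condition on
the monodromy. It applies to billiards in polycubes and to finite extensions of toral
translations. The proof builds a Margulis function from the resolvents of a family of
Laplacians. Its strict drift comes from a Poincar\'e inequality for branched covers of a
disc, whose constant does not depend on the number of branch points.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A \textit{polycube translation manifold} is obtained from finitely many copies of the cube
$[0,1]^d$, $d>1$, by gluing their facets in pairs by translations and deleting the faces of
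codimension two. We always assume that it is connected. A unit vector $v$ defines a
\textit{linear flow} $\phi^v_t$ on it, which moves points along straight lines with
velocity $v$; an orbit stops if it runs into a deleted face. When $d=2$ these manifolds are
the square-tiled surfaces. In any dimension they arise by unfolding the billiard in a room
made of unit cubes.

We will work with a larger class. Let $\Sigma\subset\T^d=\R^d/\Z^d$ be the image of
finitely many compact convex polytopes of dimension $d-2$. A \textit{branched cover} is a
connected covering $\pi\colon M\to\T^d\setminus\Sigma$ of finite degree $k$, and $\phi^v_t$
is the lift of $y\mapsto y+tv$. For a locally Lipschitz function $g\colon M\to\R$, we write
$\bar g$ for its mean and set
\[
\|g\|_{\Lip}:=\|g\|_\infty+\|\nabla g\|_\infty,\qquad
A^v_Tg(x):=\frac1T\int_0^Tg(\phi^v_tx)\,dt.
\]
The question we study is how fast $A^v_Tg$ converges to $\bar g$ for a typical $v$.

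In dimension two this is well understood. Kerckhoff, Masur and Smillie \cite{KMS} proved
that on any compact translation surface the flow is uniquely ergodic in almost every
direction. Exceptional directions do occur, as in Veech's two-sheeted examples \cite{V}.
The speed of convergence is given by the following result.

\begin{theorem}[Athreya--Forni \cite{AtF}]
On a compact translation surface, there is $\alpha>0$ such that for almost every direction
$v$, one has $|A^v_Tg(x)-\bar g|\le C(v)\|g\|_{\Lip}T^{-\alpha}$ for all $T\ge1$ and all $x$
with nonsingular forward orbit.
\end{theorem}

The proofs of these theorems use the recurrence of the Teichm\"uller flow on moduli space,
for which no counterpart is available when $d\ge3$. The extension of the Kronecker--Weyl
theorem to polycubes has been studied by Beck, Chen and Yang \cite{BCY1,BCY2}. They obtain
equidistribution results for products of a square-tiled surface with a circle and for
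certain \textit{split-coverings}, and they leave the case of a general polycube
$3$-manifold as an open problem. Higher-dimensional versions of Veech's examples are treated
by Beck and Chen \cite{BC}. In another direction, analytic methods going back to Forni
\cite{F1} and Forni--Moll \cite{FM} have recently given ergodicity and weak mixing for all
irrational triangular billiards \cite{O1,O2}, without renormalization and without a rate.

Our main result is an error term which is smaller than every negative power of $\log T$, on
every branched cover, for every nonsingular orbit.

\begin{theoalph}\label{thA}
Let $d>1$, let $M$ be a branched cover of $\T^d$, for instance a polycube translation
manifold, and let $0<\gamma<1/3$. For almost every $v\in S^{d-1}$ there is $C>0$ such that
\[
|A^v_Tg(x)-\bar g|\le C\|g\|_{\Lip}\exp(-(\log T)^\gamma)
\]
for every Lipschitz function $g$, every $T\ge1$, and every $x\in M$ whose orbit is defined
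on $[0,T]$.
\end{theoalph}

For billiards, this gives a discrepancy estimate.

\begin{theoalph}\label{thB}
Let $\Omega\subset\R^d$ be a finite union of cubes of the unit grid, with connected
interior, and let $0<\gamma<1/3$. For almost every $v\in S^{d-1}$ there is $C>0$ with the
following property. If $(x_t)_{0\le t\le T}$, $T\ge1$, is a billiard trajectory in $\Omega$
with initial velocity $v$ which avoids the faces of codimension two of the cubes, then for
every convex subset $B$ of one of the cubes,
\[
\left|\frac1T\,\mathrm{Leb}\{t\le T:\ x_t\in B\}-\frac{\mathrm{vol}(B)}{\mathrm{vol}(\Omega)}
\right|\le C\exp(-(\log T)^\gamma).
\]
\end{theoalph}

There is also a version in discrete time. Divide $\T^{d-1}$ into finitely many convex
polytopes, and let $c$ be a map with values in the symmetric group $\mathfrak S_k$ which is
constant on the interior of each of them. Assume that these constants generate a transitive
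subgroup. On $\T^{d-1}\times\{1,\dots,k\}$, let $f_\alpha(y,a):=(y+\alpha,c(y)a)$.

\begin{theoalph}\label{thC}
Let $0<\gamma<1/3$. For almost every $\alpha\in\T^{d-1}$ there is $C>0$ such that
\[
\left|\frac1n\sum_{j=1}^nh(f_\alpha^j(y,a))-\bar h\right|
\le C\|h\|_{\Lip}\exp(-(\log n)^\gamma)
\]
for every Lipschitz function $h$, every $n\ge1$, and every $(y,a)$ such that the points
$y+j\alpha$, $j\ge0$, avoid the boundaries of the polytopes.
\end{theoalph}

These results fall short of the power saving $T^{-\alpha}$ known for $d=2$. We expect a power
saving in all dimensions, but we do not prove it; Remark \ref{remlog} identifies the step
where our argument loses it. We also make no claim about any individual direction.

\section{Outline}

A Lipschitz function of mean zero is, up to a small error, a sum of derivatives
$g=\partial_wW$. To study such a term we fix a plane $P$ containing $w$, and let the
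direction of the flow vary in $P$. The manifold $M$ is foliated by surfaces parallel to $P$.
Each of them is a cover of the plane with at most $k$ sheets and, in general, infinitely
many branch points.

The Euclidean structures on $P$ with a given area form are the points $z$ of a hyperbolic
plane $\H$. Each one defines a Laplacian $\Delta_z$ along the leaves. A direction $\theta$
and a time $T$ correspond to a point $z$ at distance $\log T$ from the origin. If the time
average of $g$ is large, then $g$ correlates with a function of moderate energy for
$\Delta_z$. It is therefore enough to show that the part of $g$ in the low spectrum of
$\Delta_z$ is small for most $z$ far from the origin.

We measure this part by a truncated version $\Phi(z)$ of $\langle\Delta_z^{-s}g,g\rangle$,
with $0<s<1$. The first step is that $\Phi$ is superharmonic on $\H$, with an explicit
Laplacian. This rests on the equality of the norms of the two Cauchy--Riemann derivatives,
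which is also the starting point of \cite{F1,FM,O1}. The computation is a relative of
Forni's variational formulas for the Hodge norm \cite{F2} and of the plurisubharmonicity of
the energy on Teichm\"uller space \cite{To}. We then use $\Phi$ as a Margulis function, in
the spirit of \cite{EMM,EM}.

The main step is to show that the Laplacian of $\Phi$ is nearly as large as $\Phi$ itself. The
explicit formula only controls the pairing of $g$ with functions which have two derivatives
along the leaves. So we must approximate functions of finite energy by such functions, at
scales where a disc contains a huge number of branch points. Here we use that the leaves cover
a plane with bounded degree. The values of a function on the $k$ sheets, listed in increasing
order, are functions on the plane, as in Almgren's theory of multiple valued maps (see
\cite{DS}). This yields a Poincar\'e inequality whose constant is only logarithmic in the
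separation of the branch points.

Working with $2m+1$ dyadic scales, we get a decay rate $m^{-2/s}$ per unit of hyperbolic
distance, up to errors $e^{-cm}$. Balancing the two gives the exponent $s/(s+2)$, which tends
to $1/3$ as $s\to1$. Finally, equidistribution on the base torus converts this estimate in the
mean into an estimate for every orbit.

\section{Background}

We give $M$ the volume lifted from $\T^d$, of total mass $k$. Functions are real valued, and
$\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(M)$. We write $a\lesssim b$ if
$a\le Cb$ for a constant $C$ depending only on $M$ and, once they have been chosen, on a plane
$P$ and an exponent $s$.

\subsection{Branched covers}

Since $\Sigma$ has codimension two,
\begin{equation}\label{vol}
\mathrm{vol}\{y\in\T^d:\ \dist(y,\Sigma)<\delta\}\lesssim\delta^2.
\end{equation}
Let $T\ge1$ and $\delta\le1$. Sampling the segment $y+[0,T]v$ at intervals of length $\delta$,
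we get
\begin{equation}\label{tube}
\mathrm{vol}\{y:\ \dist(y+[0,T]v,\Sigma)\le\delta\}\lesssim\delta T.
\end{equation}
In particular $\phi^v_t$ is defined almost everywhere for all times, and it preserves the
volume.

\begin{lem}\label{lemdiv}
For every Lipschitz function $b$ and every $0<\delta<1/10$, there is a smooth compactly
supported vector field $V$ on $M$ such that
\[
\|V\|_{C^2}\lesssim\delta^{-2}\|b\|_\infty,\qquad
\|b-\bar b-\dv V\|_{L^1}\lesssim\delta\|b\|_{\Lip}.
\]
\end{lem}

\begin{proof}
Cut the unit cube by finitely many hyperplanes whose union contains the points lying over
$\Sigma$. The open cells are convex and lift to $M$. Since $M$ is connected, any two lifted
cells are joined by a chain in which consecutive cells meet a common ball of $M$. The
Poincar\'e inequality on these finitely many convex sets gives
$\|\psi-\bar\psi\|_{L^1}\lesssim\|\nabla\psi\|_{L^1}$ for $\psi\in C_c^\infty(M)$. By the
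Hahn--Banach theorem, there is a vector field $V_0$ with $\|V_0\|_\infty\lesssim\|b\|_\infty$
and $\dv V_0=b-\bar b$ in the sense of distributions on $M$.

Let $\chi$ be a smooth cutoff, equal to $0$ within distance $2\delta$ of $\Sigma$ and to $1$
beyond distance $4\delta$, with derivatives of order $j$ of size $O(\delta^{-j})$. Let $V$ be
the product of $\chi$ with the mollification of $V_0$ at scale $\delta$. Where $\chi=1$, the
error $b-\bar b-\dv V$ is $O(\delta\|b\|_{\Lip})$. Elsewhere it is
$O(\delta^{-1}\|b\|_\infty)$, on a set of volume $O(\delta^2)$.
\end{proof}

\subsection{Transverse planes}

A two-dimensional linear subspace $P\subset\R^d$ is \textit{transverse} if it is complementary
to the direction space of each polytope of $\Sigma$. Fix such a plane. For $y\in\T^d$, define
\[
\Lambda_y:=\{p\in P:\ y+p\in\Sigma\},\qquad
M_y:=\{(p,x)\in P\times M:\ \pi(x)=y+p\}.
\]
Then $M_y$ is a $k$-fold covering of $P\setminus\Lambda_y$, possibly disconnected. We give it
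the area lifted from $P$, and we view functions on $M$ as functions on $M_y$.

A translate of $P$ meets a translate of a polytope of $\Sigma$ in at most one point. Hence
\begin{equation}\label{density}
\#(\Lambda_y\cap D)\lesssim1\quad\text{for every unit disc }D\subset P.
\end{equation}
For each polytope $F$ of $\Sigma$, the map $(p,\xi)\mapsto\xi-p$ on $P\times F$ has constant
nonzero Jacobian. So there is a finite measure $\nu$ on $\Sigma$, a sum of multiples of the
$(d-2)$-dimensional volumes on the polytopes, such that for all Borel sets $E\subset P$ and
$Z\subset\Sigma$,
\begin{equation}\label{palm}
\mathrm{vol}\{y:\ y+p\in Z\text{ for some }p\in E\}\le\mathrm{area}(E)\,\nu(Z).
\end{equation}
Moreover, for $0<\delta\le1$,
\begin{equation}\label{close}
\nu\{\xi:\ \Lambda_\xi\text{ contains some }p\text{ with }0<|p|<\delta\}\lesssim\delta.
\end{equation}
Indeed, if $\xi\in F$ is such a point, then $\xi+p$ lies in one of finitely many integer
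translates $F'$ of the polytopes. By transversality, the affine spans of $F$ and $F'$ are
different. They have the same dimension, so the points of $F$ within distance $\delta$ of the
span of $F'$ have measure $O(\delta)$.

\subsection{Frames}

Let $\H$ be the set of Euclidean norms on $P$ which have the same area element as the standard
one. We call its points \textit{frames}. If $e_\theta,e_\theta^\perp$ is the standard
orthonormal basis rotated by $\theta$, and $t\ge0$, the frame $z=(t,\theta)$ is given by
\[
|p|_z^2=e^{-2t}(p\cdot e_\theta)^2+e^{2t}(p\cdot e_\theta^\perp)^2.
\]
These are polar coordinates, with polar angle $2\theta$, for the invariant metric of curvature
$-4$ on $\H=\mathrm{SL}(2,\R)/\mathrm{SO}(2)$. Let $\Delta_\H$ be its Laplacian and let
$\Av_tF$ be the average of $F(t,\theta)$ over $\theta$. For a smooth function $F$ on $\H$,
\begin{equation}\label{radial}
\frac{d}{dt}\Av_tF=\int_0^t\frac{\sinh2\tau}{\sinh2t}\,\Av_\tau(\Delta_\H F)\,d\tau.
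\end{equation}

Let $D_z(r):=\{p\in P:\ |p|_z<r\}$. We denote by $\beta(z;R,\sigma)$ the volume of the set of
$y\in\T^d$ such that $\Lambda_y\cap D_z(R)$ contains two distinct points at $z$-distance less
than $\sigma$.

\begin{lem}\label{lemsep}
For $t\ge0$, $R>0$ and $0<\sigma\le1$, we have $\Av_t\,\beta(\cdot\,;R,\sigma)\lesssim
R^2\sqrt\sigma$.
\end{lem}

\begin{proof}
By \eqref{palm}, $\beta(z;R,\sigma)\lesssim R^2\nu(Z_z)$, where $Z_z$ is the set of $\xi$ such
that $\Lambda_\xi$ contains some $p\ne0$ with $|p|_z<\sigma$. By \eqref{close}, the vectors $p$
with $|p|<\sqrt\sigma$ contribute $O(\sqrt\sigma)$. For a fixed $p$, the inequality
$|p|_z<\sigma$ requires $|p|\le\sigma e^t$, and it holds for a set of $\theta$ of measure
$O(\sigma e^{-t}/|p|)$. By \eqref{density}, the sum of these measures over the remaining
$p\in\Lambda_\xi$ is $\lesssim\sigma e^{-t}(\sigma^{-1/2}+\sigma e^t)\lesssim\sqrt\sigma$.
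\end{proof}

\subsection{Dirichlet forms}

Let $\W$ be the space of $f\in L^2(M)$ whose first derivatives along $P$, in the sense of
distributions on $M$, belong to $L^2(M)$. The space $C_c^\infty(M)$ is dense in $\W$. To see
this, first truncate $f$ to make it bounded. Then multiply it by a logarithmic cutoff between
the distances $\delta^2$ and $\delta$ from $\Sigma$; by \eqref{vol}, the gradient of this cutoff
tends to $0$ in $L^2$. Finally, mollify.

Given $z\in\H$, let $X,Y$ be the derivatives along a $z$-orthonormal basis of $P$, and put
\[
\nabla_zf:=(Xf,Yf),\qquad q_z(f,h):=\langle Xf,Xh\rangle+\langle Yf,Yh\rangle,\qquad
q_z(f):=q_z(f,f).
\]
Integrating by parts and using density, we obtain
\begin{equation}\label{null}
\langle Xf,Yh\rangle=\langle Yf,Xh\rangle,\qquad f,h\in\W.
\end{equation}
Let $\Delta_z\ge0$ be the self-adjoint operator of the closed form $q_z$. Truncation decreases
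$q_z$, so for each $\mu>0$ the operator $R_{\mu,z}:=\mu(\mu+\Delta_z)^{-1}$ is a contraction of
$L^\infty(M)$. We will use the two variational identities
\begin{align}
\langle(\mu+\Delta_z)^{-1}g,g\rangle&=\sup_{\psi\in\W\setminus\{0\}}
\frac{\langle g,\psi\rangle^2}{\mu\|\psi\|^2+q_z(\psi)},\label{dual}\\
K_{r,z}(u):=\inf_{h\in C_c^\infty(M)}\big(\|u-h\|^2+r^2q_z(h)\big)
&=\big\langle r^2\Delta_z(1+r^2\Delta_z)^{-1}u,u\big\rangle.\label{Kfun}
\end{align}

\section{General equidistribution for flows, billiards \& skew products}

The three theorems follow from an estimate in the mean over the directions of a single plane.
Its proof is completed in Section \ref{secend}.

\begin{theo}\label{thmean}
Let $P$ be a transverse plane and let $0<\gamma<1/3$. There is $C>0$ such that for every unit
vector $w\in P$, every $W\in C_c^\infty(M)$ and every $T\ge1$,
\[
\int_0^{2\pi}\|A_T^{e_\theta}\partial_wW\|^2\,d\theta
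\le C\|W\|_{C^2}^2\exp(-(\log T)^\gamma).
\]
\end{theo}

\subsection{Proof of Theorem \ref{thA}}

Fix $\gamma<\gamma_1<\gamma_2<1/3$, and set $T_n:=2^n$ and $\eta_n:=\exp(-n^{\gamma_1})$. For
$x$ whose orbit is defined on $[0,T_n]$, let
\[
E_n^v(x):=\sup_{\|g\|_{\Lip}\le1}|A^v_{T_n}g(x)-\bar g|.
\]

\subsubsection{An estimate for most points}

We claim that for almost every $v$ and all sufficiently large $n$,
\begin{equation}\label{L1}
\int_ME_n^v\lesssim\eta_n.
\end{equation}

Write $\eta=\eta_n$. Take a partition of unity on $\T^d$ consisting of $O(\eta^{-d})$
nonnegative functions, supported in balls of radius $\eta$, with Lipschitz norms
$O(\eta^{-1})$. Each function whose ball avoids $\Sigma$ lifts to $k$ functions on $M$. Call
these lifts $b_1,\dots,b_J$, and put $b_0:=1-\sum_{a\ge1}b_a$. Then $\int b_0\lesssim\eta^2$ by
\eqref{vol}. If $\|g\|_{\Lip}\le1$, then $g$ differs by $O(\eta+b_0)$ from a combination of
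$b_1,\dots,b_J$ with coefficients in $[-1,1]$. Therefore
\begin{equation}\label{net}
\int_ME_n^v\lesssim\eta+\sum_{a=1}^J\|A^v_{T_n}b_a-\bar b_a\|_{L^1}.
\end{equation}

Fix a basis of unit vectors $w_1,\dots,w_d$, none of which lies in the direction space of a
polytope of $\Sigma$. Lemma \ref{lemdiv} with $\delta=\eta^{d+2}$ gives
\[
b_a-\bar b_a=\sum_{i=1}^d\partial_{w_i}W_{a,i}+e_a,\qquad
\|W_{a,i}\|_{C^2}\lesssim\eta^{-2d-4},\qquad\sum_a\|e_a\|_{L^1}\lesssim\eta.
\]
For each $i$, almost every plane $P$ containing $w_i$ is transverse. For such a plane, Theorem
\ref{thmean} with exponent $\gamma_2$ gives
\[
\int_0^{2\pi}\eta^{-1}\sum_a\|A_{T_n}^{e_\theta}\partial_{w_i}W_{a,i}\|\,d\theta
\le C(P)\,\eta^{-3d-5}\exp\big(-\tfrac12(n\log2)^{\gamma_2}\big).
\]
The right-hand side is summable in $n$. Hence, for almost every $\theta$, we have
$\sum_a\|A_{T_n}^{e_\theta}\partial_{w_i}W_{a,i}\|\le\eta_n$ for all large $n$. By Fubini's
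theorem, the same holds for almost every $v\in S^{d-1}$, for all $i$ at once. Since $A^v_{T_n}$
is a contraction of $L^1$, \eqref{net} gives \eqref{L1}.

\subsubsection{From most points to all points}

Fix $v$ satisfying \eqref{L1} and the Diophantine condition $|\xi\cdot v|\ge c|\xi|^{-d}$ for
$\xi\in\Z^d\setminus\{0\}$. Almost every $v$ has both properties, and constants may now depend
on $v$.

Let $F(y)$ be the maximum of $E_n^v$ on $\pi^{-1}(y)$ if $y+[0,T_n]v$ avoids $\Sigma$, and let
$F(y):=2$ otherwise. Put $\delta:=T_n^{-2}$, and let $B$ be the set of $y$ such that this
segment comes within distance $\delta$ of $\Sigma$. If $y\notin B$ and $|y'-y|\le\delta$, then
each orbit segment over $y'$ is parallel to an orbit segment over $y$, at distance at most
$\delta$. So for all $y,y'$ with $|y'-y|\le\delta$,
\[
F(y')\le F(y)+\delta+2\cdot\mathbf 1_B(y).
\]
Mollifying the right-hand side at scale $\delta$, we get a smooth function $H\ge F$ with
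$\|H\|_{C^{2d+1}}\lesssim\delta^{-2d-1}$. By \eqref{L1} and \eqref{tube},
$\int H\lesssim\eta_n+T_n^{-1}\lesssim\eta_n$. Expanding $H$ in Fourier series, we obtain for
every $y$
\[
\frac1T\int_0^TH(y+tv)\,dt\lesssim\eta_n+\frac1T\sum_{\xi\ne0}|\hat H(\xi)|\,|\xi|^d
\lesssim\eta_n+\frac{T_n^{4d+2}}T.
\]

Now let $T$ be large, and let $n$ be the largest integer with $T_n^{4d+3}\le T$. If
$\|g\|_{\Lip}\le1$ and the orbit of $x$ is defined on $[0,T]$, then
\[
|A^v_Tg(x)-\bar g|\lesssim\frac1T\int_0^{T-T_n}F(\pi(x)+tv)\,dt+\frac{T_n}T\lesssim\eta_n.
\]
As $n$ is comparable to $\log T$ and $\gamma_1>\gamma$, this proves Theorem \ref{thA}.\qed

\subsection{Proof of Theorem \ref{thB}}

Glue the $2^d$ images of $\Omega$ under the coordinate reflections along their boundary facets,
in the usual way, and delete the faces of codimension two. This gives a polycube translation
manifold $M$. It is connected, because $\Omega$ has boundary facets orthogonal to every axis.
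Billiard trajectories lift to orbits of $\phi^v_t$, and $B$ lifts to a union $\tilde B$ of
$2^d$ convex sets. For the path distance on $M$ and $0<\eta<1$, set
\[
g^-:=\min\{1,\dist(\cdot,M\setminus\tilde B)/\eta\},\qquad
g^+:=\max\{0,1-\dist(\cdot,\tilde B)/\eta\}.
\]
Then $g^-\le\mathbf 1_{\tilde B}\le g^+$ and $\|g^\pm\|_{\Lip}\lesssim\eta^{-1}$. The two
functions differ only over the $\eta$-neighbourhood of the boundaries of these convex sets, whose
volume is $O(\eta)$ uniformly in $B$. It remains to apply Theorem \ref{thA} with an exponent
$\gamma'\in(\gamma,1/3)$ and $\eta=\frac12\exp(-\frac12(\log T)^{\gamma'})$.\qed

\subsection{Proof of Theorem \ref{thC}}

In $\T^{d-1}\times[0,1]\times\{1,\dots,k\}$, identify $(y,1,a)$ with $(y,0,c(y)a)$ when $y$ is
interior to one of the polytopes, and delete the other points at heights $0$ and $1$. The result
is a branched cover $M$ of $\T^d$, which is connected by transitivity. For
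$\alpha\in[0,1)^{d-1}$, the return map to height $1$ of the flow with velocity $(\alpha,1)$ is
$f_\alpha$. Fix a smooth function $b$ of integral $1$, compactly supported in $(0,1)$, and put
\[
g(y,t,a):=b(t)\,h(y+(1-t)\alpha,a).
\]
Then $\bar g=\bar h$ and $\|g\|_{\Lip}\lesssim\|h\|_{\Lip}$. The integral of $g$ along the orbit
of $(y,1,a)$ up to time $n$ is $\sum_{j=1}^nh(f_\alpha^j(y,a))$. We conclude by Theorem
\ref{thA}, after rescaling time.\qed

\section{Study of functions of small energy}

\subsection{A Poincar\'e inequality on branched covers of a disc}

In this subsection, $D(r)$ is the disc of radius $r$ centred at the origin of a Euclidean plane,
and constants depend only on $k$.

\begin{prop}\label{poinc}
Let $\Lambda\subset D(2r)$ be a finite set whose points are at mutual distance at least $\sigma$,
and let $\varpi\colon N\to D(2r)\setminus\Lambda$ be a $k$-fold covering. Let $u$ be a locally
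Lipschitz function on $N$ with bounded gradient. If $C$ is a connected component of
$\varpi^{-1}(D(r)\setminus\Lambda)$ and $u_C$ is the mean of $u$ on $C$, then
\[
\int_C|u-u_C|^2\lesssim\log(2+r/\sigma)\,r^2\int_N|\nabla u|^2.
\]
\end{prop}

\begin{proof}
Put $\rho:=\log(2+r/\sigma)$, $E:=\int_N|\nabla u|^2$ and $\ell:=\frac14\min\{\sigma,r\}$. Let
$h_1(y)\le\dots\le h_k(y)$ be the values of $u$ on $\varpi^{-1}(y)$. Locally on
$D(2r)\setminus\Lambda$, each $h_i$ is a minimum of maxima of the branches of $u$. So it extends
to a Lipschitz function on $D(2r)$, with $\int|\nabla h_i|^2\le E$. Let $a_i$ be its mean on
$D(2r)$.

For $\omega\in[0,\ell)^2$, consider the square grid of side $\ell$ which has a vertex at
$\omega$. Let $\Xi_\omega\subset D(3r/2)$ be the union of the sides of those closed squares that
meet $D(r)$, and define
\[
\delta(\omega):=\max_i\sup_{\Xi_\omega}|h_i-a_i|.
\]
We choose $\omega$ uniformly at random, and first show that
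\begin{equation}\label{grid}
\Av\,\delta(\omega)^2\lesssim\rho E.
\end{equation}
For $y\in D(3r/2)$, let $h_i^\ell(y)$ be the mean of $h_i$ on the disc of radius $\ell$ around
$y$. Average the potential estimate $|h_i(y)-a_i|\lesssim\int|\nabla h_i(y')|\,|y-y'|^{-1}dy'$
(see \cite[Lemma 7.16]{GT}) over this disc. By the Cauchy--Schwarz inequality,
\[
|h_i^\ell(y)-a_i|\lesssim\int_{D(2r)}\frac{|\nabla h_i(y')|}{|y-y'|+\ell}\,dy'
\lesssim\sqrt{\rho E}.
\]
The difference $b:=h_i-h_i^\ell$ satisfies
$\int_{D(3r/2)}(\ell^{-2}b^2+|\nabla b|^2)\lesssim E$. On each side $e$ of the grid, we have
$\sup_eb^2\lesssim\ell\int_e(\ell^{-2}b^2+|\nabla b|^2)$. We sum over the sides and average over
$\omega$; the average of the length measure on the grid is $2/\ell$ times the area. This gives
$\Av\sup_{\Xi_\omega}b^2\lesssim E$, and \eqref{grid} follows.

For almost every $\omega$, the set $\Xi_\omega$ avoids $\Lambda$. Let
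$C_\omega:=C\cap\varpi^{-1}(\Xi_\omega)$, and join two points $x,x'\in C_\omega$ by a piecewise
linear path in $C$. Each square of the grid contains at most one point of $\Lambda$. So the
projection of the path can be pushed onto $\Xi_\omega$ by a homotopy in $D(2r)\setminus\Lambda$
which fixes its endpoints. Lifting the homotopy, we see that $x$ and $x'$ are joined by a path in
$\varpi^{-1}(\Xi_\omega)$. Along this path $u$ is continuous, with values in
$\bigcup_i[a_i-\delta(\omega),a_i+\delta(\omega)]$. Hence $|u(x)-u(x')|\le2k\delta(\omega)$.

Two grids $\Xi_\omega$ and $\Xi_{\omega'}$ always cross in $D(r)$, and $C$ projects onto
$D(r)\setminus\Lambda$. Thus $C_\omega$ meets $C_{\omega'}$, and
\[
|u(x)-u(x')|\le2k(\delta(\omega)+\delta(\omega')),\qquad x\in C_\omega,\ x'\in C_{\omega'}.
\]
Square this inequality and integrate it over $C_\omega\times C_{\omega'}$, both factors having
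length $O(r^2/\ell)$. Averaging over independent $\omega,\omega'$ and using \eqref{grid}, we get
\[
\ell^{-2}\iint_{C\times C}|u(x)-u(x')|^2\lesssim(r^2/\ell)^2\rho E.
\]
The area of $C$ is at least $\pi r^2$, so the proposition follows.
\end{proof}

\begin{rem}\label{remlog}
The logarithm cannot be removed. Glue two discs of radius $2r$ crosswise along a slit of length
$\sigma\ll r$. There is a function close to $1$ on most of one sheet and to $-1$ on most of the
other, with energy of order $1/\log(r/\sigma)$. This is the reason why our argument gives a
stretched exponential of $\log T$ and not a power of $T$.
\end{rem}

\subsection{Smoothing along the leaves}

From now on a transverse plane $P$ is fixed. Let $z$ be a frame, let $r>0$, and let $u$ be a
bounded Borel function on $M$. Denote by $M_y(r)$ the part of $M_y$ lying over $D_z(r)$. Let
$\Pi_yu$ be the function on $M_y(r)$ which is equal, on each connected component, to the mean of
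$u$ on that component. Lying in the same component is an open condition, so $\Pi_yu(p,x)$ is
jointly measurable. We set
\begin{align*}
\osc_r(u)^2&:=\frac1{\pi r^2}\int_{\T^d}\int_{M_y(r)}|u-\Pi_yu|^2\,dy\\
&\phantom{:}=\frac1{\pi r^2}\int_M\int_{D_z(r)}|u(x)-\Pi_{\pi(x)-p}u(p,x)|^2\,dp\,dx.
\end{align*}
Fix a smooth bump function of integral $1$, compactly supported in the Euclidean unit disc, and
let $\kappa_r$ be its rescaling to $D_z(r)$, again of integral $1$. Define
\[
S_ru(x):=\int_P\kappa_r(p)\,\Pi_{\pi(x)-p}u(p,x)\,dp.
\]

\begin{lem}\label{smooth}
The derivatives of $S_ru$ along $P$ of order at most two are in $L^2(M)$, and
\begin{equation}\label{jackson}
\|S_ru-u\|+r\|\nabla_zS_ru\|+r^2\|\nabla_z^2S_ru\|\lesssim\osc_r(u).
\end{equation}
Moreover, for every $\sigma>0$,
\begin{equation}\label{oscK}
\osc_r(u)^2\lesssim\log(2+r/\sigma)\,K_{r,z}(u)+\beta(z;2r,\sigma)\|u\|_\infty^2.
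\end{equation}
The constants do not depend on $z$, $r$ or $\sigma$.
\end{lem}

\begin{proof}
Let $x$ move in a small convex piece of a leaf, and keep the centre $\pi(x)-p$ of the disc fixed.
As long as $p\in D_z(r)$, the point $(p,x)$ stays in the same component, so
$\Pi_{\pi(x)-p}u(p,x)$ does not change. Thus, on this piece of leaf, $S_ru$ is the convolution of
$\kappa_r$ with a bounded function. If $\partial$ is a derivative of order $j\in\{1,2\}$ in
$z$-orthonormal coordinates, then $\int\partial\kappa_r=0$, and
\[
\partial S_ru(x)=\int_P\partial\kappa_r(p)\big(\Pi_{\pi(x)-p}u(p,x)-u(x)\big)\,dp.
\]
The same formula with $\kappa_r$ in place of $\partial\kappa_r$ gives $S_ru(x)-u(x)$. Since
$|\partial\kappa_r|\lesssim r^{-2-j}$, the Cauchy--Schwarz inequality yields \eqref{jackson}.

Let $h\in C_c^\infty(M)$. Suppose that the points of $\Lambda_y\cap D_z(2r)$ are at mutual
$z$-distance at least $\sigma$. The operator $\Pi_y$ is an orthogonal projection, so Proposition
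\ref{poinc} applied to $h$ gives
\[
\int_{M_y(r)}|u-\Pi_yu|^2\lesssim\int_{M_y(r)}|u-h|^2
+\log(2+r/\sigma)\,r^2\int_{M_y(2r)}|\nabla_zh|^2.
\]
For the other $y$, the left-hand side is $O(r^2\|u\|_\infty^2)$. Integrating over $y$ and taking
the infimum over $h$, we obtain \eqref{oscK}.
\end{proof}

\section{The Margulis function}

In the rest of the paper $g=\partial_wW$ is as in Theorem \ref{thmean}, with $\|W\|_{C^2}\le1$.
In particular $\|g\|_{\Lip}\lesssim1$.

\subsection{Superharmonicity}

For $\mu>0$ and $z\in\H$, define
\[
G_\mu(z):=\langle(\mu+\Delta_z)^{-1}g,g\rangle,\qquad G(z):=\sup_{\mu>0}G_\mu(z).
\]
Let $f:=(\mu+\Delta_z)^{-1}g$. For $h=(h_1,h_2)\in\W^2$, put
$\mathcal Dh:=(Xh_1+Yh_2,\,Xh_2-Yh_1)$, and set
\[
\mathcal E_\mu(z):=\inf_{h\in\W^2}\big(\|\nabla_zf-\mathcal Dh\|^2+\mu\|h\|^2\big).
\]

\begin{lem}\label{laplace}
The function $G_\mu$ is smooth on $\H$, and $\Delta_\H G_\mu=-8\mathcal E_\mu$.
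\end{lem}

\begin{proof}
The operators $\mu+\Delta_z$ form a smooth family of isomorphisms from $\W$ to its dual, so
$G_\mu$ is smooth. Fix $z$, and use polar coordinates $(t,\theta)$ centred at $z$. In these
coordinates the Dirichlet form is
\[
\cosh(2t)\,q_z+\sinh(2t)\,(b_1\cos2\theta+b_2\sin2\theta),
\]
where
\[
b_1(f,h):=\langle Xf,Xh\rangle-\langle Yf,Yh\rangle,\qquad
b_2(f,h):=\langle Xf,Yh\rangle+\langle Yf,Xh\rangle.
\]
Let $\|\cdot\|_*$ be the norm dual to $(\mu\|\cdot\|^2+q_z)^{1/2}$. Expanding the resolvent to
second order, we find that the average of $G_\mu$ on the circle of radius $t$ around $z$ is
\begin{equation}\label{expand}
G_\mu(z)-2t^2\big(q_z(f)-\|b_1(f,\cdot)\|_*^2-\|b_2(f,\cdot)\|_*^2\big)+O(t^3).
\end{equation}
We have $b_1(f,h_1)+b_2(f,h_2)=\langle\nabla_zf,\mathcal Dh\rangle$. By \eqref{null}, we also
have $\|\mathcal Dh\|^2=q_z(h_1)+q_z(h_2)$. Therefore
\begin{align*}
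\|b_1(f,\cdot)\|_*^2+\|b_2(f,\cdot)\|_*^2
&=\sup_{h\in\W^2}\big(2\langle\nabla_zf,\mathcal Dh\rangle-\|\mathcal Dh\|^2-\mu\|h\|^2\big)\\
&=q_z(f)-\mathcal E_\mu(z).
\end{align*}
It remains to compare \eqref{expand} with $G_\mu(z)+\frac{t^2}4\Delta_\H G_\mu(z)+o(t^2)$.
\end{proof}

At the standard frame $0\in\H$, we have
$|\langle g,\psi\rangle|\le\|W\|\,q_0(\psi)^{1/2}$ for $\psi\in\W$, so $G(0)\lesssim1$ by
\eqref{dual}. The same argument shows that $G$ is finite everywhere. By Lemma \ref{laplace},
\eqref{radial} and monotone convergence,
\begin{equation}\label{Gbound}
\Av_tG\le G(0)\lesssim1,\qquad t\ge0.
\end{equation}

The next lemma says what $\mathcal E_\mu$ controls.

\begin{lem}\label{test}
If $\psi\in\W$ and $\nabla_z^2\psi\in L^2$, then
\[
|\langle g,\psi\rangle|\lesssim(\mu G_\mu(z))^{1/2}\|\psi\|
+\mathcal E_\mu(z)^{1/2}\big(\|\nabla_z\psi\|+\mu^{-1/2}\|\nabla_z^2\psi\|\big).
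\]
\end{lem}

\begin{proof}
We have $\langle g,\psi\rangle=\mu\langle f,\psi\rangle+q_z(f,\psi)$ and
$\|\mu f\|^2\le\mu G_\mu(z)$. For $h\in\W^2$, write
\[
q_z(f,\psi)=\langle\nabla_zf-\mathcal Dh,\nabla_z\psi\rangle
+\langle\mathcal Dh,\nabla_z\psi\rangle.
\]
The last term is $O(\|h\|\,\|\nabla_z^2\psi\|)$, by an integration by parts which is justified
by the density of $C_c^\infty(M)$ in $\W$. Now optimize over $h$.
\end{proof}

\subsection{The drift inequality}

Fix $0<s<1$. Let $m\ge1$ be an integer and let $\mu_j:=4^j$. We define
\[
\Phi(z):=\sum_{|j|\le m}\mu_j^{1-s}G_{\mu_j}(z),\qquad
\mathcal E(z):=\sum_{|j|\le m}\mu_j^{1-s}\mathcal E_{\mu_j}(z).
\]
Then $\Delta_\H\Phi=-8\mathcal E$ and $G_1\le\Phi$. Since
$\mu G_\mu(0)\lesssim\min\{1,\mu\}$, we also have $\Phi(0)\lesssim1$. All constants below are
independent of $m$.

\begin{prop}\label{drift}
There is $c=c(s)>0$ such that for all $t\ge0$ and $m\ge1$,
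\[
\Av_t\Phi\lesssim m^{2/s}\,\Av_t\mathcal E+e^{-cm}.
\]
\end{prop}

\begin{proof}
Fix a frame $z$, which we drop from the notation, and consider the test function
\[
u:=\sum_{|j|\le m}\mu_j^{-s}R_{\mu_j}g=F(\Delta)g,\qquad
F(\lambda):=\sum_{|j|\le m}\frac{\mu_j^{1-s}}{\mu_j+\lambda}.
\]
We have $\langle g,u\rangle=\Phi$ and $\|u\|_\infty\lesssim4^m$. Since
$\lambda^sF(\lambda)\lesssim1$, the spectral theorem gives
$\langle\Delta^su,u\rangle\lesssim\Phi$.

Let $L\ge1$ be a number to be chosen, and put $r_j:=(L\mu_j)^{-1/2}$, so that $r_{j+1}=r_j/2$
and $r_{-m}\le2^m$. For all $\lambda\ge0$,
\[
\sum_jr_j^{-2s}\frac{r_j^2\lambda}{1+r_j^2\lambda}\lesssim\lambda^s,
\]
uniformly in $L$. By \eqref{Kfun}, it follows that
$\sum_{|j|\le m}\mu_j^sK_{r_j}(u)\lesssim L^{-s}\Phi$. Set
\[
o_j:=\osc_{r_j}(u),\qquad\Theta^2:=\sum_{|j|\le m}\mu_j^so_j^2.
\]
We apply \eqref{oscK} with $\sigma:=2^{-20m}$. Then $\log(2+r_j/\sigma)\lesssim m$, and
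\begin{equation}\label{Theta}
\Theta^2\lesssim mL^{-s}\Phi+\varepsilon,\qquad
\varepsilon:=4^{3m}\beta(z;2^{m+1},\sigma).
\end{equation}

We now decompose
\[
u=S_{r_{-m}}u+\sum_{j=-m}^{m-1}\psi_j+(u-S_{r_m}u),\qquad
\psi_j:=S_{r_{j+1}}u-S_{r_j}u,
\]
and pair each term with $g$. By \eqref{jackson},
\[
\|\psi_j\|+r_j\|\nabla\psi_j\|+r_j^2\|\nabla^2\psi_j\|\lesssim o_j+o_{j+1}.
\]
Since $r_j^{-2}=L\mu_j$, Lemma \ref{test} with $\mu=\mu_j$ gives
\[
|\langle g,\psi_j\rangle|\lesssim(o_j+o_{j+1})
\big((\mu_jG_{\mu_j})^{1/2}+L(\mu_j\mathcal E_{\mu_j})^{1/2}\big).
\]
By the Cauchy--Schwarz inequality, the sum over $j$ is
$\lesssim\Theta(\Phi^{1/2}+L\mathcal E^{1/2})$. For the two remaining terms, \eqref{jackson} and
\eqref{dual} give
\begin{align*}
|\langle g,u-S_{r_m}u\rangle|&\lesssim o_m\le2^{-sm}\Theta,\\
|\langle g,S_{r_{-m}}u\rangle|&\le G^{1/2}\|\nabla S_{r_{-m}}u\|
\lesssim G^{1/2}o_{-m}/r_{-m}\le(LG)^{1/2}2^{-(1-s)m}\Theta.
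\end{align*}
Adding these estimates and using Young's inequality, we find a constant $C_0$, independent of
$L$, such that
\[
\Phi\le\tfrac14\Phi+C_0\Theta^2+L^2\mathcal E+4^{-sm}+LG\,4^{-(1-s)m}.
\]
Choose $L:=C_1m^{1/s}$, where $C_1$ is so large that the first term of \eqref{Theta} contributes
at most $\Phi/4$ to $C_0\Theta^2$. Then
\[
\Phi\lesssim m^{2/s}\mathcal E+\varepsilon+4^{-sm}+m^{1/s}4^{-(1-s)m}G.
\]
Finally we average over the circle of radius $t$. Lemma \ref{lemsep} gives
$\Av_t\varepsilon\lesssim4^{4m}2^{-10m}=4^{-m}$, and \eqref{Gbound} bounds $\Av_tG$.
\end{proof}

\subsection{Decay of the resolvent}

\begin{theo}\label{decay}
For every $0<s<1$ there is $c>0$, depending only on $M$, $P$ and $s$, such that
\[
\Av_tG_1\lesssim\exp\big(-ct^{s/(s+2)}\big),\qquad t\ge0.
\]
\end{theo}

\begin{proof}
Fix $m$ and let $n(t):=\Av_t\Phi$. By \eqref{radial}, the function $n$ is nonincreasing. For
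$t\ge2$, \eqref{radial} and Proposition \ref{drift} give
\[
-n'(t)\ge c_1\int_{t-1}^t\Av_\tau\mathcal E\,d\tau
\ge c_2m^{-2/s}\big(n(t)-Ce^{-cm}\big),
\]
where $c_1,c_2,C$ are positive constants independent of $m$ and $t$. Since
$n(2)\le n(0)\lesssim1$, we deduce that
\[
\Av_tG_1\le n(t)\lesssim e^{-cm}+\exp\big(-c_2(t-2)m^{-2/s}\big).
\]
For a given $t\ge4$, take $m=\lceil t^{s/(s+2)}\rceil$. For $t<4$ the statement follows from
$G_1\le\|g\|^2$.
\end{proof}

\section{End of the proof of equidistribution}\label{secend}

It remains to pass from $G_1$ to time averages. As in \cite{O1}, we do this by cutting off the
orbit segments which come too close to a singularity.

\begin{lem}\label{criterion}
Let $z=(t,\theta)$ and $T=e^t$. For every $0<\eta\le1$,
\[
\|A_T^{e_\theta}g\|^2\lesssim\eta+\eta^{-1}G_1(z)^{1/2}.
\]
\end{lem}

\begin{proof}
Write $\phi_\tau:=\phi_\tau^{e_\theta}$. Since the flow preserves the volume,
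$\|A_T^{e_\theta}g\|^2=\langle g,u\rangle$, where
\[
u(x):=\frac1T\int_{-T}^T\Big(1-\frac{|\tau|}T\Big)g(\phi_\tau x)\,d\tau.
\]
The segment $J:=[-T,T]e_\theta\subset P$ has $z$-length $2$. Let $\delta(x)$ be the $z$-distance
between $J$ and $\Lambda_{\pi(x)}$. Along the leaves, $\delta$ is $1$-Lipschitz for the frame $z$.
Put
\[
\chi:=\min\{1,\max\{0,\delta/\eta-1\}\}.
\]
The $2\eta$-neighbourhood of $J$ has area $O(\eta)$, so $\chi=1$ outside a set of volume
$O(\eta)$, by \eqref{palm}.

Suppose that $\delta(x)>0$. The orbits of nearby points of the same leaf then stay parallel to
that of $x$ on $[-T,T]$. Differentiating $g$ under the integral sign gives
$|\partial_{e_\theta^\perp}u|\le\|\nabla g\|_\infty$. Differentiating the kernel gives
$|\partial_{e_\theta}u|\le2\|g\|_\infty/T$. The vectors $Te_\theta$ and $T^{-1}e_\theta^\perp$
form a $z$-orthonormal basis, so $|\nabla_zu|\lesssim1$ on $\{\delta>0\}$.

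Hence $\chi u$ is bounded and locally Lipschitz along the leaves, with
$|\nabla_z(\chi u)|\lesssim\eta^{-1}$. In particular it belongs to $\W$. By \eqref{dual},
\[
\langle g,u\rangle=\langle g,(1-\chi)u\rangle+\langle g,\chi u\rangle
\lesssim\eta+\eta^{-1}G_1(z)^{1/2}.\qedhere
\]
\end{proof}

\subsection*{Proof of Theorem \ref{thmean}}

By homogeneity we may assume that $\|W\|_{C^2}\le1$. Given $\gamma<1/3$, choose $s<1$ with
$s/(s+2)>\gamma$, and let $c$ be given by Theorem \ref{decay}. Put $t:=\log T$ and
$\eta:=\exp(-\frac c4t^{s/(s+2)})$. We average Lemma \ref{criterion} over $\theta$ and use
Jensen's inequality:
\[
\int_0^{2\pi}\|A_T^{e_\theta}g\|^2\,d\theta\lesssim\eta+\eta^{-1}(\Av_tG_1)^{1/2}\lesssim\eta.
\]
This is $O(\exp(-(\log T)^\gamma))$. Theorem \ref{thmean} is proved, and with it Theorems
\ref{thA}, \ref{thB} and \ref{thC}.\qed

\end{document}
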